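\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\botimes}{\mathbin{\overline{\otimes}}}
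\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Rel}{Rel}

\begin{document}

\title{Algebraic $K$-Theory of the Hyperfinite II$_1$ Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute Quillen's higher algebraic $K$-groups of the hyperfinite II$_1$ factor. They vanish in positive even degrees, and in odd degrees the Borel regulator identifies them with the real numbers. We also prove that the higher $K$-groups of every McDuff factor are rational vector spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be the hyperfinite II$_1$ factor, that is, the weak closure of
\[
M_2(\C)\otimes M_2(\C)\otimes M_2(\C)\otimes\cdots
\]
in the representation given by the trace. Regard $R$ as a ring without topology, and form Quillen's groups $K_n(R)=\pi_n(BGL(R)^+)$. If $n=2q-1$ is odd, then the formula
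\[
(g_0,\dots,g_n)\longmapsto i^{q-1}\int_{\Delta^n}\Tr\bigl((P^{-1}dP)^n\bigr),
\qquad P=\sum_{k=0}^n s_k\,g_kg_k^*,
\]
in which the $s_k$ are barycentric coordinates, defines a real-valued cocycle on $GL(R)$. It determines a homomorphism
\[
\reg\colon K_n(R)\longrightarrow \R .
\]
For $n=1$ this is twice the logarithm of the Fuglede--Kadison determinant. On $K_n(\C)$ it is a nonzero multiple of Borel's regulator; compare \cite{Ham,Kar}. We shall prove that it is the only invariant.

\begin{theorem*}[See Theorem~\ref{thm-main} below]
For $n\ge 1$,
\[
K_n(R)\cong
\begin{cases}
\R & n=1,3,5,\dots\\
0 & n=2,4,6,\dots,
\end{cases}
\]
and in odd degrees the isomorphism is the regulator.
\end{theorem*}

This also determines the integral homology of the discrete group $GL(R)$; see Corollary~\ref{cor-homology}. One part of the argument applies to all \emph{McDuff factors}, meaning the II$_1$ factors $M$ with separable predual for which $M\cong M\botimes R$.

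\begin{theorem*}[See Corollary~\ref{cor-rational} below]
If $M$ is a McDuff factor, then $K_n(M)$ is a rational vector space for every $n\ge1$. In particular, the algebraic and topological $K$-groups of $M$ with finite coefficients agree in positive degrees.
\end{theorem*}

The case $n=1$ of these theorems is due to Fack and de la Harpe \cite{FH}, and L\"uck and R\o rdam computed $K_1$ for all von Neumann algebras \cite{LR}. In higher degrees, complete computations have been made for algebras with room for infinitely many copies of a given module. The $K$-groups of a properly infinite von Neumann algebra vanish (compare \cite{HM}), those of a stable $C^*$-algebra are its topological $K$-groups \cite{SW}, and those of a stable Fr\'echet algebra are expressed in \cite{CT} through topological $K$-theory and algebraic cyclic homology. None of this applies to a II$_1$ factor, and we know of no earlier computation of $K_n(R)$ for any $n\ge2$. See \cite{Har,Ros} for surveys. We shall not consider negative $K$-groups.

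The main difficulty is that algebraic $K$-theory has no evident continuity properties. Every finite subset of $R$ almost commutes with large matrix algebras, but it may generate $R$, and then it commutes exactly only with the scalars.

The proof has three parts. The first is an Eilenberg swindle: if classes can always be moved to corners of arbitrarily small trace without increasing their complexity, then they vanish. This extends the halving argument of \cite{FH} to higher degrees; see Section~\ref{sec-families}. The second part produces \emph{exactly} commuting matrix algebras, locally on any given cycle, at the price of using unbounded operators. From this we obtain divisibility; see Sections~\ref{sec-absorption} and~\ref{sec-divisibility}. The third part shows that a large multiple of a class with zero regulator can be moved to a comparatively small corner. It combines a rigidity argument with Goodwillie's theorem on nilpotent ideals and a computation in Hochschild homology; see Sections~\ref{sec-continuity}--\ref{sec-main}.

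\section{Families of modules and an Eilenberg swindle}
\label{sec-families}

Until the end of Section~\ref{sec-continuity}, $M$ will be any McDuff factor. We shall express all uniformity statements by working with families of modules.

\subsection{Basic definitions}

By a \emph{module} we shall mean a projection $E\in M\botimes B(\ell^2)$ with $\dim E=\Tr(E)<\infty$. The morphisms from $E$ to $F$ are the elements $x=FxE$, and the \emph{rank} of $x$ is the trace of its support projection. If $E\ne0$, then $\End(E)\cong M$.

\begin{definition}
Let $J$ be a set and let $t\colon J\to[0,\infty)$ be any function. Denote by $\cP(t)$ the additive category of families of modules $(E_j)_{j\in J}$ with $\dim E_j=O(t_j)$, and of uniformly bounded families of morphisms. Denote by $K(t)$ its connective $K$-theory spectrum.
\end{definition}

Implied constants never depend on $j$. If $t>0$ and $\dim E=t$, then $\cP(t)$ is equivalent to the category of finitely generated projective modules over $\End(E)\cong\ell^\infty(J,M)$. Indices with $t_j=0$ may always be discarded.

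Families may be pulled back along maps of index sets. They may also be summed over the fibers of a map, provided that the fibers are countable and $t$ is summable on each of them. For $L\colon J\to\N=\{1,2,\dots\}$ there is a functor
\[
T_L\colon\cP(t)\longrightarrow\cP(Lt),\qquad (E_j)\longmapsto (E_j\otimes\C^{L_j}).
\]
We write $G(t)$ for the cofiber of $T_L\colon K(t)\to K(Lt)$.

Suppose that $\cP_0\subseteq\cP(t)$ is defined by further conditions of the form $\dim E=O(t')$. The quotient $\cP(t)/\cP_0$ is obtained by dividing out the morphisms whose ranks satisfy the same conditions. This is a Karoubi quotient, and so
\begin{equation}
\label{eq-localization}
K(\cP_0)\longrightarrow K(t)\longrightarrow K(\cP(t)/\cP_0)
\end{equation}
is a cofiber sequence \cite{CP}.

\subsection{The regulator}
\label{sec-regulator}

Let $n$ be odd. The form $\Tr((P^{-1}dP)^n)$ on the cone of positive invertible elements is closed, and is invariant under $P\mapsto gPg^*$. So the formula in the introduction does define a cocycle. It is additive under direct sums, and it is Lipschitz for the trace norm on any set where the $g_k^{\pm1}$ are bounded. Applying it at each index, we assign to $z\in K_n(t)$ a real function $\reg z=O(t)$. For even $n$ we put $\reg=0$.

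For odd $n$ the regulator is nonzero on $K_n(\C)$, by Borel's theorem \cite{Bor}. Tensoring a suitable class with modules of suitable dimensions, we obtain
\begin{equation}
\label{eq-z0}
z_0\in K_n(t)\quad\text{with}\quad\reg z_0=t .
\end{equation}

\subsection{Standard cycles}

Fix $n\ge1$, and let $F(t)$ be either $\pi_nG(t)$ or $K_n(t)$. We shall show that all classes in $F(t)$ are represented by cycles of one fixed shape. This is a version with bounds of the fact that $K$-theory commutes with products \cite{Car,KW}; for a similar use of coverings, see \cite{Gai}.

Let $\cG(t)$ be the category whose objects are pairs $(E_+,E_-)$ of objects of $\cP(Lt)$. An arrow to $(E'_+,E'_-)$ is an isomorphism class of data consisting of $H\in\cP(Lt)$, $H'\in\cP(t)$ and isomorphisms
\[
\alpha_+\colon E_+\oplus H\oplus T_LH'\to E'_+,\qquad
\alpha_-\colon E_-\oplus H\to E'_- .
\]
This is a homotopy quotient category as in \cite{Gra}. Under direct sum its classifying space is the infinite loop space of $G(t)$. To obtain $K(t)$ instead, put $L=1$ and omit $H'$.

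\begin{definition}
Divide the torus $\T^n$ into $3^n$ equal cubes. A \emph{standard cycle} consists of an integer $L$ and a functor $\Phi$ from the poset of cells to the category $\cG$ for a one-point index set, such that every arrow has a representative with $\|\alpha_\pm\|\le2$ and $\|\alpha_\pm^{-1}\|\le2$. Its \emph{size} is the largest of the numbers $\dim E_\pm/L$.
\end{definition}

A family of standard cycles of size $O(t)$ defines a map $\T^n\to B\cG(t)$. Integration over the framed manifold $\T^n$ gives a class in $F(t)$. This construction commutes with pullbacks and with sums.

\begin{proposition}
\label{prop-standard}
Every class in $F(t)$ is represented by a family of standard cycles of size $O(t)$.
\end{proposition}

\begin{proof}
Represent the class by a map $\T^n\to S^n\to B\cG(t)$. Up to homotopy this is a map $f\colon\T^n\to|\Pi|$ followed by a functor $\Phi\colon\Pi\to\cG(t)$, where $\Pi$ is a finite poset.

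By a metric on an object we mean a positive invertible endomorphism. For a chain $\sigma=(p_0<\dots<p_k)$, let $\mathfrak M(\sigma)$ be the convex set of choices of metrics on the two objects in $\Phi(p_0)$ and on the objects $H,H'$ of the $k$ successive arrows. Forming orthogonal sums gives compatible affine maps $\mathfrak M(\sigma)\to\mathfrak M(\sigma')$ for $\sigma'\subseteq\sigma$.

Let $D(p)$ be the closed star of $p$ in the barycentric subdivision of $|\Pi|$, and put $D(\sigma)=\bigcap_{p\in\sigma}D(p)$. Each point of $D(\sigma)$ is a convex combination of barycenters of chains containing $\sigma$. So by choosing one element of each $\mathfrak M(\sigma)$ and interpolating, we obtain continuous maps
\[
\nu_\sigma\colon D(\sigma)\longrightarrow\mathfrak M(\sigma)
\]
that are compatible with passage to faces.

Now divide $\T^n$ into $(3r)^n$ cubes. For a closed cell $c$, put
\[
\sigma(c)=\{\,p: f(c)\cap D(p)\ne\emptyset\,\}.
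\]
By compactness, if $r$ is large then $\sigma(c)$ is a chain, and $f(c)$ lies as close as we please to some point $y(c)\in D(\sigma(c))$. The order-preserving map $p(c)=\max\sigma(c)$ is homotopic to $f$, because both maps carry $c$ into the contractible set $\bigcup_{p\in\sigma(c)}D(p)$. Give $\Phi(p(c))$ the metrics $\nu_{p(c)}(y(c))$. If $c\subseteq c'$, then the arrow from $\Phi(p(c))$ to $\Phi(p(c'))$ is isometric for the metrics at $y(c')$. By uniform continuity it satisfies the required norm bounds when $r$ is large.

Finally, take the direct sum of this functor over the fibers of the $r^n$-fold covering $\T^n\to\T^n$. The result is a family of standard cycles of size $O(t)$. It represents the transfer of the original map \cite{KP}, and transfer does not change the integral over the framed torus.
\end{proof}

\subsection{The swindle}

\begin{definition}
A class $u\in F(t)$ is \emph{negligible} if there is a class in $F(t/m)$, on the index set of all $(j,m)\in J\times\N$, whose restriction to each $J\times\{m\}$ is $u$.
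\end{definition}

This makes sense because $\cP(t/m)=\cP(t)$ when $m$ is fixed.

\begin{proposition}
\label{prop-swindle}
Suppose that for all $J$, $t$ and $L$, every class in $\pi_nG(t)$ is negligible. Then all these classes are zero. The same holds for the classes in the kernel of the regulator on $K_n(t)$.
\end{proposition}

\begin{proof}
Take as index set the set of all standard cycles (with zero regulator, in the second case), and take $t$ to be the size. The tautological class is negligible. Apply Proposition~\ref{prop-standard} to the class in $F(t/m)$ that this provides, and restrict to one large $m$. We obtain an assignment $\Phi\mapsto\Phi'$, from our index set to itself, that reduces size by a factor of at least two, and for which the families $(\Phi)$ and $(\Phi')$ define the same class.

Now let $u$ be any class of the given kind, represented by $(\Phi_j)_{j\in J}$, and let $\Phi_j^{(i)}$ be the iterates of $\Phi_j$. By pullback, $(\Phi_j^{(i)})$ and $(\Phi_j^{(i+1)})$ define the same class in $F(2^{-i}t)$, on the set of all pairs $(j,i)$. Summing over $i\ge0$ gives
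\[
\Bigl[\,\bigoplus_{i\ge0}\Phi^{(i)}\Bigr]=\Bigl[\,\bigoplus_{i\ge1}\Phi^{(i)}\Bigr]\in F(t),
\]
and therefore $u=0$.
\end{proof}

\section{An absorption theorem for affiliated operators}
\label{sec-absorption}

In this section we shall convert approximate commutation into exact commutation.

\subsection{Preliminaries}

Let $\cU(M)$ be the algebra of operators affiliated with $M$, and put
\[
|x|_0=\inf\bigl\{\,\eta: x=x'+x'',\ \|x'\|\le\eta,\ \rank x''\le\eta\,\bigr\}.
\]
This gives a complete metric for the measure topology, and multiplication is uniformly continuous on sets that are bounded in measure \cite{FK}. We shall use the following elementary facts.
\begin{enumerate}[\rm (i)]
\item For each $x$, the operator $x+\theta$ is invertible for all but countably many $\theta\in\C$, since the dimensions of the eigenspaces of $x$ have sum at most one.
\item If $c$ is invertible and $|c-1|_0<\eta\le\frac12$, then $|c^{-1}-1|_0\le2\eta$. So inversion is continuous on the group of invertible elements.
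\item If the $c_i$ are invertible and $\sum|c_i-1|_0$ is small, then the products $c_i\cdots c_1c_0$ converge to an invertible element close to $1$.
\end{enumerate}

\begin{lemma}
\label{lem-nilpotent}
The identity is a limit in measure of nilpotent elements of $R$.
\end{lemma}

\begin{proof}
Let $S\in M_\ell(\C)$ be a nilpotent Jordan block and let $\eta>0$. The matrix $1+\eta S$ is similar to a companion matrix. So a perturbation of rank one, that is, of normalized rank $1/\ell$, makes it nilpotent.
\end{proof}

The next result is due to Thom and Wang \cite{TW}. We include a short proof.

\begin{lemma}
\label{lem-heisenberg}
There exist $P,Q\in\cU(R)$ with $PQ-QP=1$.
\end{lemma}

\begin{proof}
In the Weyl algebra, let $F_k$ be the span of the $x^a\partial^b$ with $a,b<2^k$. By comparing leading terms, we see that right multiplication by $1$, $x^{2^k}$, $\partial^{2^k}$ and $x^{2^k}\partial^{2^k}$ identifies $F_k\otimes\C^4$ with $F_{k+1}$. So $\bigcup_k\End(F_k)$ embeds in $R$. Left multiplications by $\partial$ and by $x$ map a subspace of $F_k$ of relative codimension $O(2^{-k})$ into $F_k$. Extend them to $P_k,Q_k\in\End(F_k)$. Since left and right multiplications commute, $P_{k+1}-P_k$ and $Q_{k+1}-Q_k$ have normalized rank $O(2^{-k})$. So does $[P_k,Q_k]-1$. Now pass to the limit in measure.
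\end{proof}

\subsection{A deformation of the flip}
\label{sec-flip}

Fix a finite set $V$ and an integer $L$, and put $I=V\times\{1,\dots,L\}^2$. Using different tensor factors of $R$, choose the following three mutually commuting pieces of data in $\cU(R)$:
\begin{enumerate}[\rm (i)]
\item A unital $*$-homomorphism $f\colon M_L(\C)\to R$, with matrix units $f_{ab}$.
\item An element $s$ with $s^\ell=0$ for some $\ell$.
\item Mutually commuting pairs $(P_w,Q_w)$ as in Lemma~\ref{lem-heisenberg}, one for each nonempty word $w$ of length less than $\ell$ in the alphabet $I$.
\end{enumerate}
Put $Q_\emptyset=1$ and
\[
h_i=-\sum_{|w|\le\ell-2}Q_wP_{iw},\qquad H_v=\sum_{a,b}h_{vab}f_{ab},
\]
so that $[h_i,Q_{i'w}]=-\delta_{ii'}Q_w$. If we replace $(P_w,Q_w)$ by $(\theta^{|w|}P_w,\theta^{-|w|}Q_w)$, then $H_v$ is multiplied by $\theta$. So we may arrange that each $1+H_v$ is invertible and as close to $1$ as we please.

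Let $\mu=(\mu_v)_{v\in V}$ be unital homomorphisms from $M_L(\C)$ into an algebra that commutes with all of these data. Form the flips
\[
\omega_v=\sum_{a,b}\mu_v(e_{ba})f_{ab},
\]
which satisfy $\omega_v^2=1$ and $\Ad(\omega_v)f=\mu_v$. Put $x_{vab}=\mu_v(e_{ba})-\delta_{ab}$, write $x_w$ for the product of these elements along a word $w$, and define
\[
g_v=1+H_v+s(\omega_v-1),\qquad
W(\mu)=\sum_{|w|<\ell}s^{|w|}x_wQ_w .
\]
The element $W(\mu)$ is a truncated iterated-integral series. It has the inverse
\[
\overline W(\mu)=\sum_{r<\ell}\bigl(1-W(\mu)\bigr)^r .
\]

\begin{lemma}
\label{lem-flip}
Each $g_v$ is invertible, and $\Psi_v(\mu_v)=\Ad(g_v)f$ satisfies
\[
\Psi_v(\mu_v)=\Ad\bigl(W(\mu)\bigr)\Ad(1+H_v)f .
\]
\end{lemma}

\begin{proof}
Since $s^\ell=0$, we have $[h_i,W]=-sx_iW$, that is, $(h_i+sx_i)W=Wh_i$. Since $W$ commutes with $f$, it follows that $g_vW=W(1+H_v)$.
\end{proof}

Thus the simultaneous conjugacy class of the $\Psi_v(\mu_v)$ does not depend on $\mu$. On the other hand, if $s\to1$ and $H_v\to0$ in measure, then $g_v\to\omega_v$. So for given $\mu$, Lemma~\ref{lem-nilpotent} allows us to make each $\Psi_v(\mu_v)$ as close to $\mu_v$ as we please. Here and below, distances between homomorphisms are measured on matrix units.

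\subsection{Absorption}

Write $M=M_0\botimes R_1\botimes R_2\botimes\cdots$, with each $R_k\cong R$. For $\Lambda\subseteq\N$, let $R_\Lambda$ be the tensor product of the $R_k$ with $k\in\Lambda$.

\begin{theorem}
\label{thm-absorption}
Let $\Lambda\subseteq\N$ be infinite, let $L\ge1$ and let $\eta>0$. Suppose given a collection of subsets $\sigma$ of a finite set $V$, and invertible elements $\rho_{\sigma v}\in\cU(M)$ for $v\in\sigma$. There exist a unital $*$-homomorphism $\mu^0\colon M_L(\C)\to R_\Lambda$, unital homomorphisms $\mu_v\colon M_L(\C)\to\cU(R_\Lambda)$, and invertible elements $y_\sigma\in\cU(M)$ such that:
\begin{enumerate}[\rm (i)]
\item $y_\sigma\rho_{\sigma v}$ commutes with $\mu_v$ whenever $v\in\sigma$.
\item Each $y_\sigma$ is within $\eta$ of $1$, and each $\mu_v$ is within $\eta$ of $\mu^0$.
\item $y_\sigma$ commutes with every element that commutes with $R_\Lambda$ and with all the $\rho_{\sigma v}$, $v\in\sigma$.
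\end{enumerate}
\end{theorem}

\begin{proof}
We shall choose $k_0<k_1<\cdots$ in $\Lambda$. Let $\mu^0_v=\mu^0$ take values in $R_{k_0}$, and define
\[
\mu_v^{i+1}=\Psi_v(\mu^i_v)
\]
using data in $\cU(R_{k_{i+1}})$. Choose these data so that $\mu^i_v$ converges to a homomorphism $\mu_v$ within $\eta$ of $\mu^0$. Distances do not depend on which factors are used, so all the data can be fixed, in abstract copies of $\cU(R)$, before any $k_i$ is chosen.

Fix $\sigma$. For a tuple $a=(a_v)_{v\in\sigma}$ of invertible elements, let ${}^a\mu^i$ be obtained from $\mu^i$ by replacing $\mu_v^i$ with $\Ad(a_v)\mu^i_v$ for $v\in\sigma$. Call the distance from ${}^a\mu^i$ to $\mu^i$ the \emph{$i$-th error} of $a$. Using the data in $\cU(R_{k_{i+1}})$, put
\[
c_i(a)=W(\mu^i)\,\overline W({}^a\mu^i).
\]
This polynomial expression makes sense whether or not $a$ commutes with $R_{k_{i+1}}$. It equals $1$ when the error is zero. So for any prescribed $\eta_i>0$ there is some $\delta_i>0$, independent of $a$ and of all the $k$'s, such that $|c_i(a)-1|_0<\eta_i$ whenever the $i$-th error is less than $\delta_i$. Fix the $\eta_i$ with sufficiently small sum.

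Suppose that $a$ does commute with $R_{k_{i+1}}$. Then
\[
\Ad(a_v)\mu_v^{i+1}=\Psi_v({}^a\mu_v^i),
\]
and Lemma~\ref{lem-flip} shows that the $(i{+}1)$-st error of $c_i(a)a$ is zero. An arbitrary $a$ is a limit, as $k\to\infty$, of tuples of invertible elements of $M_0\botimes R_1\botimes\cdots\botimes R_{k-1}$. So if the $i$-th error of $a$ is less than $\delta_i$, then by uniform continuity we may choose $k_{i+1}$ large, and then a small scalar $\theta$, so that $c_i=c_i(a)+\theta$ is invertible, $|c_i-1|_0<\eta_i$, and the $(i{+}1)$-st error of $c_ia$ is less than $\delta_{i+1}$.

Start with $a_v=\rho_{\sigma v}$, whose $0$-th error is less than $\delta_0$ if $k_0$ is large. Repeat the step above, replacing $a$ by $c_ia$, and choosing each $k_{i+1}$ for all $\sigma$ at once. Put $y_\sigma=\lim c_i\cdots c_0$. We may suppose that $\delta_i\to0$, which gives (i), and (ii) is clear. Finally, $y_\sigma$ is obtained from the $\rho_{\sigma v}$ and from $\cU(R_\Lambda)$ by algebraic operations, inversions and limits, which gives (iii).
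\end{proof}

\section{Divisibility}
\label{sec-divisibility}

We shall use the absorption theorem to show that $T_L$ is an isomorphism on $K$-groups, even when $L$ is unbounded.

\subsection{Commuting actions on an open cover}

Keep the decomposition of $M$ from the previous section. Let $Y$ be a finite simplicial complex of dimension less than $r$, and let $\Lambda_1,\dots,\Lambda_r$ be disjoint infinite subsets of $\N$.

Write $Y^{(i)}$ for the $i$-th barycentric subdivision. For $1\le i\le r$, let $U_i$ be the union of the open stars in $Y^{(i)}$ of the vertices of $Y^{(i-1)}$. These stars are disjoint. The complement of $U_i$ is a subcomplex of $Y^{(i)}$ that meets each $d$-dimensional subcomplex of $Y^{(i-1)}$ in dimension less than $d$. Therefore
\[
Y=U_1\cup\dots\cup U_r .
\]

\begin{lemma}
\label{lem-cover}
Let $g$ be a simplicial $1$-cocycle on $Y$ with values in the invertible elements of $M$. Suppose that over a subcomplex $Y_0$ it commutes with a subalgebra $C\subseteq M_0$. Let $L\ge1$ and $\eta>0$. There is a gauge transformation on $Y^{(r)}$, by invertible elements of $\cU(M)$ that are within $\eta$ of $1$ and commute with $C$ over $Y_0$, after which the local system has a flat action of $M_L(\C)$ over each $U_i$. On each star in $U_i$ the action is given by a homomorphism into $\cU(R_{\Lambda_i})$ within $\eta$ of a $*$-homomorphism into $R_{\Lambda_i}$.
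\end{lemma}

\begin{proof}
Choose a vertex $v(\sigma)$ in each simplex $\sigma$. Apply Theorem~\ref{thm-absorption} with $\Lambda=\Lambda_1$ and $\rho_{\sigma v}=g_{v(\sigma)v}$. On $Y^{(1)}$ we obtain the equivalent cocycle
\[
g'_{\sigma\sigma'}=y_\sigma\,g_{v(\sigma)v(\sigma')}\,y_{\sigma'}^{-1}
=(y_\sigma\rho_{\sigma v})(y_{\sigma'}\rho_{\sigma'v})^{-1}
\qquad(v\in\sigma\cap\sigma').
\]
It commutes with $\mu_v$ on the closed star of $v$. Moreover, if $g$ commutes over some subcomplex with an element of the commutant of $R_{\Lambda_1}$, then by part (iii) of the theorem so do $y$ and $g'$. So we may repeat the construction with $\Lambda_2,\dots,\Lambda_r$ without disturbing the actions already obtained.
\end{proof}

\subsection{The divisibility theorem}

\begin{theorem}
\label{thm-divisibility}
For all $J$, $t$ and $L$, and all $n\ge1$, the map $T_L\colon K_n(t)\to K_n(Lt)$ is an isomorphism.
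\end{theorem}

\begin{proof}
By Proposition~\ref{prop-swindle} it suffices to show that every $u\in\pi_nG(t)$, $n\ge1$, is negligible. The plus construction does not change suspension spectra. So there are a finite simplicial pair $(Y,Y_0)$, an object $E\in\cP(t)$, and a cocycle $g$ on $Y$ with values in $\operatorname{Aut}(T_LE)$, and in $\operatorname{Aut}(E)$ over $Y_0$, such that $u$ is in the image of the stable homotopy group $\pi_n^s(Y,Y_0)$.

Pull everything back to $J\times\N$. Let $\cP_0$ consist of the families of dimension $O(t/(mL^a))$ for every $a$. By \eqref{eq-localization}, it suffices to show that $u$ vanishes in the cofiber $C_0$ of
\[
T_L\colon K(\cP(t)/\cP_0)\longrightarrow K(\cP(Lt)/\cP_0).
\]

Let $r>\dim Y$. Put $L_0=L$ and $L_1=\dots=L_r=L^2$. For $I\subseteq\{0,\dots,r\}$, let $\cQ_I$ be the category of those objects of $\cP(Lt)/\cP_0$ with commuting actions of $M_{L_i}(\C)$, $i\in I$, that are isomorphic to objects of the form $E'\otimes\bigotimes_{i\in I}\C^{L_i}$. A morphism that commutes with the actions modulo $\cP_0$ agrees modulo $\cP_0$ with its average over the clock and shift matrices, since averaging multiplies the rank of the error by at most a fixed power of $L$. Hence
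\[
\cQ_I\simeq\cP\Bigl(Lt\Big/\prod_{i\in I}L_i\Bigr)\Big/\cP_0 ,
\]
and the forgetful functors correspond to the $T_{L_i}$. Let $C_i$ be the total cofiber of the cube of spectra $K(\cQ_I)$, $I\subseteq\{0,\dots,i\}$.

We claim that $\pi_nC_{i-1}\to\pi_nC_i$ is injective. The spectrum $C_{i-1}$ is the cofiber of a map $T_L$, namely the one in direction $0$. Consider the map between two such cofibers that is induced by a further application of $T_L$. It is null on the target of the first map $T_L$, and it becomes null when followed by the connecting map of the second. So the composition of two such maps is null. Since $L_i=L^2$, the spectrum $C_i$ is the cofiber of such a composition into $C_{i-1}$. This proves the claim.

It remains to show that $u$ vanishes in $C_r$. For each index $(j,m)$, apply Lemma~\ref{lem-cover} to the factor $\End(E_j)\otimes M_L(\C)$, with $C=M_L(\C)$, with $L^2$ in place of $L$, and with $\eta$ a small constant multiple of $e^{-L}/m$. An operator within $\eta$ of zero, or a sum of polynomially many such operators, is the sum of an operator of small norm and an operator whose rank is disregarded modulo $\cP_0$. So the gauge transformations define isomorphisms in $\cP(Lt)/\cP_0$. For the same reason, if $\mu$ is one of the actions, and $\mu^0$ is the nearby $*$-homomorphism, then the intertwiner $\sum_a\mu(e_{a1})\mu^0(e_{1a})$ is invertible in this category. It commutes with the actions for the other values of $i$.

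For $I\subseteq\{1,\dots,r\}$ put $U_I=\bigcap_{i\in I}U_i$, with $U_\emptyset=Y$. We have shown that the given local system lifts, compatibly in $I$, to local systems on the pairs $(U_I,U_I\cap Y_0)$ with values in $(\cQ_I,\cQ_{I\cup\{0\}})$. Since the $U_i$ cover $Y$, the total cofiber of this cube of pairs is contractible. So the map $Y/Y_0\to C_r$ is null.
\end{proof}

\begin{corollary}
\label{cor-rational}
For $n\ge1$ the groups $K_n(t)$, and in particular $K_n(M)$, are rational vector spaces. The groups $K_n(M;\Z/k)$ and $K_n^{\mathrm{top}}(M;\Z/k)$ are both zero.
\end{corollary}

\begin{proof}
If $L$ is constant, then $T_L$ is multiplication by $L$. For the last assertion, recall that $K_0(M)=\R$ and $K_1^{\mathrm{top}}(M)=0$.
\end{proof}

\section{Two continuity properties}
\label{sec-continuity}

From now on every index set will be equipped with a function $m\colon J\to\N$, as well as with $t>0$. On $J\times\N$, this function is the second coordinate. Put $\eps=1/m$. Let $\cI_N$ be the ideal of morphisms whose trace norm is $O(\eps^Nt)$, and for $a\ge0$ write
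\[
\cP^a=\cP(m^at),\qquad \cP^a_N=\cP^a/\cI_N .
\]
The central element $\eps$ is nilpotent in $\cP^a_N$. Over any subset of $J$ on which $m$ is bounded, the category $\cP_N^a$ is zero.

\subsection{Reduction modulo \texorpdfstring{$\eps$}{epsilon}}

The following telescoping argument is modeled on the proofs of homotopy invariance for stabilized algebras; see \cite{CT}.

\begin{proposition}
\label{prop-mod-eps}
Let $n\ge1$ and $z\in K_n(t)$. The pullback of $z$ to $J\times\N$ vanishes in $K_n(\cP^a/\eps)$ for some $a$.
\end{proposition}

\begin{proof}
Let $A=\ell^\infty(J,M)$, so that $z\in K_n(A)$. Consider the category of sequences of free $C^\infty(\Delta^p,A)$-modules whose ranks grow polynomially in $m$. Its morphisms are the sequences of matrices each of whose derivatives is bounded uniformly in $m$. Let $\mathcal E_p$ be this category modulo $\eps$, and let $\varphi_s$ be the functor that comes from contracting $\Delta^p$ towards a vertex by the factor $s$. By the mean value theorem,
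\[
\bigoplus_{i=1}^{m}\varphi_{i/m}=\bigoplus_{i=0}^{m-1}\varphi_{i/m}
\quad\text{on $\mathcal E_p$.}
\]
So $\varphi_1$ and $\varphi_0$ agree on $K$-groups, and $K(\mathcal E_0)\to|K(\mathcal E_\bullet)|$ is an equivalence. But $|BGL(C^\infty(\Delta^\bullet,A))|$ is the classifying space of the topological group $GL(A)$. Hence $K_n(A)\to K_n(\mathcal E_0)$ factors through $K_n^{\mathrm{top}}(A)$.

For odd $n$ the latter group is zero. For even $n$ it is detected by the Chern character for the center-valued trace, which vanishes on flat bundles \cite{Kar}. So $z$ vanishes in $K_n(\mathcal E_0)$, and hence in $\varinjlim_aK_n(\cP^a/\eps)$.
\end{proof}

\subsection{A relation between endomorphisms}

Fix an integer $k\ge1$. Let $\cV$ be the category of families of finite-dimensional Hilbert spaces of dimension $O(m^{k+1})$, and of uniformly bounded linear maps, modulo the maps of uniformly bounded rank. Consider the exact category of pairs $(V,\kappa)$ with $V\in\cV$ and $\kappa\in\End(V)$, in which a sequence is exact if it is split exact in $\cV$.

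\begin{lemma}
\label{lem-endomorphisms}
In the Grothendieck group of this category,
\[
[\C^{m^k},0]=[\C^{m^k},\eps^k].
\]
\end{lemma}

\begin{proof}
Let $S_d$ be multiplication by $u$ on $\C[u]/(u^d)$, with the monomials orthonormal. Let $\lambda$ be $0$ or $\eps^k$. The endomorphism $\lambda+S_{id}$ is an extension of $\lambda+S_d$ by $\lambda+S_{(i-1)d}$. Taking the direct sum over $i=1,\dots,m$ and canceling, we find that $\lambda+S_{md}$ has the same class as the sum of $m$ copies of $\lambda+S_d$. Apply this with $d=m^r$ and with multiplicity $m^{k-r-1}$, for $r=0,\dots,k-1$. All dimensions involved are $O(m^{k+1})$, and we obtain
\[
[\C^{m^k},\lambda+S_{m^k}]=[\C^{m^k},\lambda].
\]

Now put $d=m^k$ and $\lambda=1/d$. On polynomials of degree less than $d$, the translations $\exp(\pm\lambda\,d/du)$ have norm at most $e$. They conjugate $\lambda+S_d$ to multiplication by $u$ modulo $(u-\lambda)^d$. This differs from $S_d$ by an operator of rank one, so the two are equal in $\cV$.
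\end{proof}

\subsection{Rigidity}

The next result plays the role that rigidity for infinitesimal neighborhoods plays in Suslin's work \cite{Sus}, with modules of small dimension taking the place of divisible subgroups.

\begin{theorem}
\label{thm-rigidity}
Given $n\ge1$ and $a$, there are integers $N$ and $b$, and a power $L$ of $m$, with the following property. If $z\in K_n(\cP^a)$ vanishes in $K_n(\cP^a_N)$, then $T_Lz\in K_n(\cP^b)$ is in the image of $K_n(Lt/m)$.
\end{theorem}

\begin{proof}
We may assume that $a$ is an integer. Put
\[
k=a+n+1,\qquad L=m^{k(n+1)},\qquad b=a+(k+1)(n+1),
\]
and $\delta_i=\eps^{k(n+1-i)+1}$ for $0\le i\le n+1$. Choose $E$ with $\dim E=m^at$, and let $B$ be $\End(E)$ modulo the elements of rank $O(\eps^{n+2}t)$. Multiplication by $\eps$ is injective on $B$. If $N=k(n+1)+n+3$, then by Chebyshev's inequality $\cI_N$ maps into $\delta_0B$. So $z$ vanishes in $K_n(B/\delta_0)$.

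Form the simplicial rings
\[
B^i_p=B[u_0,\dots,u_p]\big/(u_0+\dots+u_p-\delta_i),
\]
with central variables and the usual simplicial operators. Let $\cX^i_p$ be the additive category generated by $B^i_p\otimes\cV^{\otimes i}$, with tensor products over $\ell^\infty(J)$, and localized at all morphisms that are invertible modulo $(\eps,u_0,\dots,u_p)$. Tensoring with $\C^{m^k}\in\cV$ and substituting $\eps^ku_l$ for $u_l$ gives simplicial functors
\begin{equation}
\label{eq-transition}
\cX^i_\bullet\longrightarrow\cX^{i+1}_\bullet .
\end{equation}

More generally, for fixed $p$, each pair $(V,\kappa)$ defines a functor $\cX_p^i\to\cX_p^{i+1}$: tensor with $V$, and substitute $u_l\otimes\kappa$ for $u_l$ when $l\ge1$. This preserves the ideal $(\eps,u_0,\dots,u_p)$, so it is defined on the localization. Exact sequences of pairs give exact sequences of functors. By Lemma~\ref{lem-endomorphisms} and Quillen's additivity theorem, \eqref{eq-transition} induces the same map on $K$-groups as does the pair $(\C^{m^k},0)$, and that map factors through $\cX_0^{i+1}$.

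Let $C^i_p$ be the cofiber of the split injection $K(\cX_0^i)\to K(\cX^i_p)$. We have shown that $C^i_p\to C^{i+1}_p$ is zero on homotopy groups. Therefore $|C^i_\bullet|\to|C^{i+1}_\bullet|$ lowers the skeletal filtration on homotopy groups. Since the $C^i_p$ are connective and $C^i_0=0$, the composition of $n+1$ of these maps is zero on $\pi_{n+1}$. It follows that
\begin{equation}
\label{eq-kernel}
\ker\bigl(K_n(\cX_0^0)\to\pi_n|K(\cX^0_\bullet)|\bigr)\quad\text{vanishes in $K_n(\cX_0^{n+1})$.}
\end{equation}

The simplicial ring $\Q[u_0,\dots,u_p]$ is the symmetric algebra of a contractible simplicial vector space, and so it is a flat resolution of $\Q$ over $\Q[u]$, where $u=\sum u_l$. Since $\delta_0$ is not a zero divisor, $B^0_\bullet$ is therefore a resolution of $B/\delta_0$. So the simplicial monoid of matrices over $B^0_\bullet$ that are invertible over $B/\delta_0$ has classifying space $BGL(B/\delta_0)$. These matrices are invertible in $\cX^0_\bullet$. Hence $K_n(B)\to\pi_n|K(\cX^0_\bullet)|$ factors through $K_n(B/\delta_0)$, and \eqref{eq-kernel} shows that $z$ vanishes in $K_n(\cX_0^{n+1})$.

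Finally, taking actual tensor products defines a functor
\[
\cX_0^{n+1}\longrightarrow\cP^b/\cP(Lt/m).
\]
Indeed, the morphisms that were divided out in $B$ and in $\cV$ give morphisms of ranks $O(m^{(k+1)(n+1)-n-2}t)$ and $O(m^{a+(k+1)n}t)$, and both bounds equal $O(Lt/m)$. Moreover every endomorphism $1+\eps x$ is invertible in the target, since the indices with $m\le2\|x\|$ contribute nothing to it. The functor carries $z$ to $T_Lz$, and so \eqref{eq-localization} completes the proof.
\end{proof}

\section{Hochschild homology and relative \texorpdfstring{$K$}{K}-theory}
\label{sec-hochschild}

From now on $M=R$. Hochschild and cyclic homology are taken over $\Q$, with algebraic tensor products. Let $Z_N$ be the space of complex functions on $J$ modulo those that are $O(\eps^Nt)$. The trace gives a map $HH_0(\cP_N^a)\to Z_N$.

\subsection{Preliminaries}

Write $A_N$ for the endomorphism ring in $\cP^0_N$ of an object of dimension $t$. It is a quotient of $\ell^\infty(J,R)$. Since $R\botimes R\cong R$, we may form tensor products of modules. The following lemma shows that the choice of isomorphism does not matter.

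\begin{lemma}
\label{lem-embeddings}
On any finite subset of $A_N$, the endomorphism induced by a family of unital embeddings $R\to R$ agrees with an inner automorphism.
\end{lemma}

\begin{proof}
At each index, approximate the given elements in trace norm, as closely as necessary, by elements of a matrix subalgebra. Any two unital embeddings of a matrix algebra into $R$ are unitarily equivalent.
\end{proof}

\begin{lemma}
\label{lem-scaling}
For $r\colon J\to\N$, the inclusion $\cP(t)\to\cP(rt)$ induces the map $c\mapsto T_r(c/r)$ on Hochschild homology. The same holds for quotients by ideals that are respected by tensoring with bounded families of $r\times r$ matrices.
\end{lemma}

\begin{proof}
The two maps are the products with the classes of $e_{11}$ and of $1/r$ in $HH_0$ of the algebra of bounded families of $r\times r$ matrices. But $e_{11}-1/r=D-SDS^{-1}$, where $S$ is the cyclic shift and $D$ is diagonal with entries $1-i/r$, for $i=1,\dots,r$.
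\end{proof}

\subsection{Unitary cycles}

Let $\pi\colon\Gamma\to A_N^\times$ be a group homomorphism whose values lift to unitary elements. Let $X$ be a $\Q\Gamma$-module, and let $\xi\colon X\to A_N$ be equivariant for conjugation. For $y\in H_k(\Gamma,X)$, denote by $\langle\pi,\xi,y\rangle$ its image under
\[
H_k(\Gamma,X)\longrightarrow H_k(\Gamma,A_N)\cong HH_k(\Q\Gamma,A_N)\longrightarrow HH_k(A_N).
\]

\begin{lemma}
\label{lem-unitary}
Let $\gamma>0$ and $\eta=1/\lceil m^\gamma\rceil$. If $c\in HH_k(A_N)$, then after replacing $A_N$ by $M_{k+1}(A_N)$, the class $\eta^kc$ has the form $\langle\pi,\mathrm{id},y\rangle$.
\end{lemma}

\begin{proof}
By the normalization theorem for simplicial modules, $c$ has a representative $\sum x\otimes a_1\otimes\dots\otimes a_k$ each of whose faces is zero. Form the Lie algebra chain
\[
\sum xe_{k0}\otimes\zeta_1\wedge\dots\wedge\zeta_k,\qquad
\zeta_r=\eta\,(a_re_{r-1,r}-a_r^*e_{r,r-1}).
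\]
Each term of its boundary is a $\Q$-linear function of one face of the representative, and so it is a cycle. Antisymmetrization and the matrix trace carry it to
\[
\sum x\otimes\eta a_1\otimes\dots\otimes\eta a_k .
\]
This is homologous to $\eta^kc$. Indeed, inserting $\eta$ as an extra tensor factor gives a chain whose boundary moves $\eta$ from one position to the preceding one.

The $\zeta_r$ are skew-adjoint and $\eta$ is nilpotent. So they generate a finite-dimensional nilpotent Lie algebra $\mathfrak g$ over $\Q$, and the elements of $\Gamma=\exp\mathfrak g$ lift to unitary elements. The Hopf algebras $\Q\Gamma$ and $U(\mathfrak g)$ have the same completion. Its bar complex computes both $H_*(\Gamma,X)$ and $H_*(\mathfrak g,X)$ whenever a power of the augmentation ideal annihilates $X$. For trivial $X$ see \cite{Pic} and \cite[Sec.~5]{SW}; the general case follows by filtering $X$. Both maps to Hochschild homology factor through this completed complex (compare \cite{CW}), and the lemma follows.
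\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}
\label{thm-hochschild}
Given $k$ and $N$, there is some $N'$, independent of $J$, $t$ and $m$, with the following property. For every $\gamma>0$ the map
\[
HH_k(\cP^0_{N'})\longrightarrow HH_k(\cP^\gamma_N)
\]
is zero if $k\ge1$, and is zero on the kernel of the trace if $k=0$.
\end{theorem}

\begin{proof}
We use induction on $k$, and we may assume that $\gamma\le1$. By Lemma~\ref{lem-scaling}, with $r=\eta^{-k}$, and Lemma~\ref{lem-unitary}, it suffices to treat classes of the form $\langle\pi,\xi,y\rangle$. This reduction costs one unit of $N$ and an arbitrarily small part of $\gamma$. We may also assume that $\xi$ is the inclusion of either the trace-zero part of $A_{N'}$ or, if $k\ge1$, the scalar functions.

Put $\pi_i=\pi^{\otimes2^i}$. In the two cases respectively, define
\[
\xi_i(x)=2^{-i}\sum_{l=1}^{2^i}1^{\otimes(l-1)}\otimes x\otimes1^{\otimes(2^i-l)}
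\qquad\text{and}\qquad
\xi_i(x)=2^{-i}x .
\]
We regard each tensor power of $R$ as the endomorphism algebra of a module of dimension $t$. Put $D=\lceil2N\log_2m\rceil$, and use the index set
\[
J'=\{\,(j,i):0\le i<D_j\,\}.
\]
Since $\pi$ lifts to unitary elements, $(\pi_i)$ and $(\pi_{i+1})$ are well-defined homomorphisms modulo $\cI_{N'-2N}$ over $J'$. The families $(\xi_i)$ and $(\xi_{i+1})$ take bounded values and are equivariant.

Write $\sum y'\otimes y''\in H_*(\Gamma,X)\otimes H_*(\Gamma,\Q)$ for the coproduct of $y$. By the K\"unneth formula,
\[
\langle\pi_i\otimes\pi_i,\xi_i\otimes1,y\rangle
=\sum\langle\pi_i,\xi_i,y'\rangle\times\langle\pi_i,1,y''\rangle ,
\]
and similarly for $1\otimes\xi_i$. Take $N'$ large, and pass to $HH_k(\cP^{\gamma/2}_{N+1})$ over $J'$.

In the trace-zero case, the terms with $\deg y'<k$ vanish by induction. By Lemma~\ref{lem-embeddings} the remaining term is $\langle\pi_i,\xi_i,y\rangle$. In this case $\xi_{i+1}=\frac12(\xi_i\otimes1+1\otimes\xi_i)$. In the scalar case, the terms with $0<\deg y'<k$ vanish by induction, and the two extreme terms both equal $\langle\pi_i,\xi_i,y\rangle$. In this case $\xi_{i+1}=\frac12\xi_i\otimes1$. So in both cases
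\[
\langle\pi_{i+1},\xi_{i+1},y\rangle=\langle\pi_i,\xi_i,y\rangle
\quad\text{as classes over $J'$.}
\]

Now sum over $i$ and cancel. Since $D=O(\log m)$, we obtain
\[
\langle\pi,\xi,y\rangle=\langle\pi_D,\xi_D,y\rangle\in HH_k(\cP^\gamma_N).
\]
In the trace-zero case the summands of $\xi_D(x)$ are orthogonal. So in both cases the normalized $L^2$-norm of $\xi_D(x)$ is $O(2^{-D/2})=O(\eps^N)$. Hence $\xi_D=0$ modulo $\cI_N$.
\end{proof}

\subsection{Relative \texorpdfstring{$K$}{K}-groups}

Fix $n\ge1$, and write
\[
\Rel^a_N=K_n\bigl(\cP^a_N,(\eps)\bigr).
\]
Goodwillie's theorem \cite{Goo} states that $K_n(B,I)\cong HC_{n-1}(B,I)$, naturally, for every nilpotent ideal $I$ in a $\Q$-algebra $B$. If $n=2q-1$, then we compose this isomorphism with the periodicity map $S^{q-1}$ to $HC_0$ and with the trace, and obtain
\[
\tr\colon\Rel_N^a\longrightarrow Z_N .
\]
For even $n$ we put $\tr=0$.

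\begin{proposition}
\label{prop-relative}
Given $a$ and $N$, there is some $N'\ge N$ such that the kernel of $\tr$ on $\Rel^a_{N'}$ vanishes in $\Rel_N^{a+n+2}$.
\end{proposition}

\begin{proof}
Replacing $t$ by $m^{a'}t$, we see that Theorem~\ref{thm-hochschild} applies to the inclusions $\cP^{a'}\to\cP^{a''}$ whenever $a'<a''$. Use the exact sequences
\[
HH_k\longrightarrow HC_k\stackrel{S}\longrightarrow HC_{k-2}
\]
and induction on $k$. It follows that if $N'$ is large, then a class in the kernel of $\tr$ vanishes in the absolute group $HC_{n-1}(\cP^{a+1}_N)$. So in $\Rel_N^{a+1}$ it comes from $HC_n(\cP_N^{a+1}/\eps)$.

By Lemma~\ref{lem-scaling} with $r=m$, each inclusion $\cP_N^{a'}/\eps\to\cP_N^{a'+1}/\eps$ is zero on Hochschild homology. By the same exact sequences, the composition of $n+1$ of them is zero on $HC_n$.
\end{proof}

\section{The \texorpdfstring{$K$}{K}-groups of the hyperfinite factor}
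\label{sec-main}

In odd degrees, Proposition~\ref{prop-relative} leaves one complex invariant. We shall see that one of its two real dimensions is accounted for by the regulator, and the other by a Bott element.

\subsection{Real scalars}

Let $p$ be a real function on $J$ with $p=O(m^c)$, where $c\ge0$. Tensor with families of modules whose dimensions are the positive and negative parts of $p$, and subtract. We obtain a map
\[
\Rel_N^a\longrightarrow\Rel^{a+c}_{N-c},\qquad v\longmapsto p\,v .
\]
It is additive in $p$. By Lemma~\ref{lem-embeddings} it is also multiplicative in $p$, and $1$ acts as the identity. If $p=O(\eps^{a+N})$, then $p$ acts as zero on $\Rel_N^a$, because the modules involved become zero in $\cP^a_N$.

Every automorphism in $\cP^a_N$ lifts to an automorphism in $\cP^a$: take any lift, and alter it on the spectral subspace where its absolute value is small. Since the regulator cocycle is Lipschitz for the trace norm, it therefore defines maps
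\[
\reg\colon\Rel^a_N\longrightarrow K_n(\cP_N^a)\longrightarrow Z_N .
\]
Both $\reg$ and $\tr$ commute with multiplication by $p$.

\subsection{The Bott element}

Let $n=2q-1$. The factor $R$ contains unitary elements with $UV=e^{i\eps}VU$. A tensor product of $q$ such pairs gives a representation of $\Z^{2q}$ modulo $\eps$ on a module of dimension $t$. This is the familiar almost flat bundle on the torus. Integration over $\T^{2q}$ gives a class $\beta\in K_{2q}(\cP^0/\eps)$. Put
\[
w=\partial\beta\in K_n\bigl(\cP^0,(\eps)\bigr).
\]

\begin{lemma}
\label{lem-bott}
If $p$ is a bounded real function and $p\,w=0$ in $\Rel^a_{q+1}$ for some $a$, then $p=O(\eps)$.
\end{lemma}

\begin{proof}
A flat bundle on a finite complex, with fiber in $\cP^a_{q+1}/\eps$, defines an idempotent over the piecewise polynomial functions on that complex. Since $\eps$ is nilpotent, the idempotent lifts to $\cP^a_{q+1}$, uniquely up to conjugacy. If $\Theta$ is the curvature of a connection on the lift, then the class of $\Tr(\Theta^q)$ is an additive characteristic class \cite{Kar}. It gives a homomorphism
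\[
K_{2q}(\cP^a_{q+1}/\eps)\longrightarrow Z_{q+1}
\]
that vanishes on the image of $K_{2q}(\cP^a_{q+1})$, since there the lift is flat.

The bundle that defines $\beta$ lifts to a projectively flat bundle. Its curvature is $\pm i\eps$ times a scalar $2$-form representing the standard symplectic class of $\T^{2q}$. So the value of our homomorphism on $p\beta$ is a nonzero constant times $p\,\eps^qt$. If $p\,w=0$, then $p\beta$ lifts to $K_{2q}(\cP^a_{q+1})$, and therefore $p\,\eps^q=O(\eps^{q+1})$.
\end{proof}

\subsection{The computation}

\begin{proposition}
\label{prop-zero-regulator}
Let $n\ge1$, and let $z\in K_n(t)$ have zero regulator. There is some $a'$ such that the pullback of $z$ to $J\times\N$ vanishes in $K_n(\cP_N^{a'})$ for every $N$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop-mod-eps}, the pullback lifts to a class $v\in K_n(\cP^a,(\eps))$ for some integer $a$. If $n$ is even, then Proposition~\ref{prop-relative} finishes the proof.

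Let $n=2q-1$. After increasing $a$, the class $z_0$ of \eqref{eq-z0} has a lift $v_0$ too. Fix a large $N$, and let $N'$ be as in Proposition~\ref{prop-relative}. Any three complex numbers are linearly dependent over $\R$. So there are real functions with $p^2+p_0^2+p_1^2=1$ and
\[
p\tr v+p_0\tr v_0+p_1\tr w=0\in Z_{N'} .
\]
Proposition~\ref{prop-relative} gives $p\,v+p_0v_0+p_1w=0$ in $\Rel_N^{a+n+2}$. Apply the regulator. It vanishes on $v$ and on $w$, and so $p_0=O(\eps^N)$. Therefore
\begin{equation}
\label{eq-relation}
p\,v+p_1w=0\in\Rel^{a+n+2}_{N-a}.
\end{equation}

Put $c=a+q+1$, and consider the set of indices where $|p|\le\eps^c$. Over this set $p\,v$ vanishes in $\Rel_{q+1}^{a+n+2}$, and so $p_1=O(\eps)$ by Lemma~\ref{lem-bott}. Thus $p$, $p_0$ and $p_1$ are all $O(\eps)$ there. This forces $m$ to be bounded on the set, which may therefore be discarded.

On the remaining indices $1/p=O(m^c)$. Multiply \eqref{eq-relation} by $1/p$ and pass to absolute $K$-theory, where $w$ vanishes. We find that $z$ vanishes in $K_n(\cP^{a+n+2+c}_{N-a-c})$. Neither $a$ nor $c$ depends on $N$, and the proposition follows.
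\end{proof}

\begin{theorem}
\label{thm-main}
If $n\ge1$ is odd, then $\reg\colon K_n(R)\to\R$ is an isomorphism. If $n\ge2$ is even, then $K_n(R)=0$.
\end{theorem}

\begin{proof}
Surjectivity in odd degrees follows from \eqref{eq-z0}, with $J$ a point and $t$ arbitrary. For the rest, by Proposition~\ref{prop-swindle} it suffices to show that, for all $J$ and $t$, every $z\in K_n(t)$ with zero regulator is negligible.

Pull $z$ back to $J\times\N$. By Proposition~\ref{prop-zero-regulator} and Theorem~\ref{thm-rigidity}, there are $b$ and a power $L$ of $m$ such that $T_Lz\in K_n(\cP^b)$ comes from $K_n(Lt/m)$. By Theorem~\ref{thm-divisibility} there is then a class $z'\in K_n(t/m)$ with
\[
T_Lz=T_Lz'\in K_n(\cP^b).
\]
Restrict to $J\times\{m\}$. There all of these categories are equal to $\cP(t)$, and $T_L$ is multiplication by a positive integer. By Corollary~\ref{cor-rational}, the restriction of $z'$ is $z$. So $z$ is negligible.
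\end{proof}

\begin{corollary}
\label{cor-homology}
In positive degrees, the integral homology of the discrete group $GL(R)$ is the exterior algebra over $\Q$ on the graded vector space that has one copy of $\R$ in each odd degree.
\end{corollary}

\begin{proof}
The homotopy groups of the connected $H$-space $BGL(R)^+$ are rational vector spaces, and hence so are its reduced integral homology groups. By \cite[Appendix]{MM}, its rational homology is the free graded-commutative algebra on its homotopy groups.
\end{proof}

\end{document}
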